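\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{Dimension-Free Screening Threshold for the\\ Gaussian Measure on a Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that each eigenvalue of the normalized covariance of the discrete Gaussian on a lattice falls from nearly $1$ to nearly $0$ while the temperature changes by a universal factor. The bounds depend neither on the lattice nor on its dimension, and are optimal up to the constants in the exponents.
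\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Several models of Statistical Mechanics are instances of a single object: a Gaussian weight restricted to a lattice $L$ in a Euclidean space of large dimension $n$. Examples are the Coulomb gas of unrestricted integer charges, the vortices of the Villain model, the monopoles of Villain gauge theory and the integer-valued free field. The same measure is a basic tool in the geometry of numbers, \cite{Ba}, and in lattice cryptography, \cite{MR}.

Let $X\in L$ have probability proportional to $e^{-\beta|x|^2/2}$, and consider
$$
\Sigma_\beta=\beta\,\E[XX^T]\;.
$$
At high temperature the lattice is invisible and $\Sigma_\beta$ is close to the identity; for a Coulomb gas, this means that external charges are screened. At low temperature $\Sigma_\beta$ is close to zero and the gas is an insulator. Each of the $n$ eigenvalues therefore travels from $1$ to $0$, and different eigenvalues may do so at very different temperatures. This paper is about the following question: {\it can an eigenvalue remain at an intermediate value over an arbitrarily large ratio of temperatures, or is there a bound valid for all lattices in all dimensions?}

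For special lattices much is known. The insulating phase predicted by Kosterlitz and Thouless, \cite{KT}, was established by Fr\"ohlich and Spencer, \cite{FS1}, who also treated four dimensional gauge theory, \cite{FS2}. G\"opfert and Mack, \cite{GM}, analysed screening in three dimensions, and Bauerschmidt, Park and Rodriguez, \cite{BPR}, found the scaling limit of the planar integer-valued field at high temperature. These proofs are expansions built on the geometry of $\Z^d$.

For general lattices there are two main tools. The first is positivity, in the form of Poisson summation and of the correlation inequality of Regev and Stephens-Davidowitz, \cite{RS1}. It gives $0<\Sigma_\beta<1$ and $\Sigma_{4\beta}\le\Sigma_\beta$, but no rate of decay. In fact the measure $|x|^{-n/2}dx$ is positive and is a multiple of its own Fourier transform, and yet, used in place of the counting measure of $L$, it gives $\Sigma_\beta=1/2$ at every temperature.

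The second tool is the reverse Minkowski theorem, conjectured by Dadush (see \cite{DR}) and proved in \cite{RS2}: if all sublattices of $L$ have covolume at least one, then $X=0$ with probability at least $2/3$ once $\beta\ge C(1+\log n)^2$. The case of integral lattices is studied in \cite{RS3}. Recently Letwin, Reis and Rothvoss, \cite{LRR}, derived the theorem from a strongly log-concave lift with universal constants. Results of this type control the total mass and, through it, the {\it trace} of $\Sigma_\beta$. For $\Z^n$ the trace is of order $n\beta e^{-\beta/2}$, so it gives no information on the largest eigenvalue until $\beta$ is of order $\log n$. Moreover, the hypothesis on covolumes does not imply any dimension-free bound on that eigenvalue (Proposition \ref{p.opt}).

Here we answer the question. If an eigenvalue equals $1/2$ at $\beta$, then it is at most $Ce^{-c\sqrt s}$ at $s\beta$ and at least $1-Ce^{-c\sqrt s}$ at $\beta/s$. The largest eigenvalue decays faster, as $Ce^{-cs}$. All constants are numerical, and neither $\sqrt s$ nor $s$ can be replaced by a larger order. In particular, the covariance of {\it every integral lattice} is exponentially small in $\beta$ in operator norm. We do not know a printed formulation of the question in this generality; to our knowledge no dimension-free decay was available, even for the largest eigenvalue of an integral lattice.

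We do not obtain the optimal constants. In particular, we do not settle the conjecture that $\Z^n$ has the largest Gaussian mass among stable or integral lattices, \cite{RS2}, \cite{RS3}; see \cite{Ko} and \cite{SDS} for recent special cases.

\section{Definitions and Results}

For a symmetric matrix $A$ we write $A[u]=\langle u,Au\rangle$. Inequalities between matrices are meant in the sense of quadratic forms, and a number stands for that multiple of the identity.

Let $L\subset\R^n$ be a lattice of rank $n$. For $\beta>0$, let $P_\beta$ be the probability on $L$ proportional to $e^{-\beta|x|^2/2}$, and set
\begin{equation}
\Sigma_\beta=\Sigma_\beta(L):=\beta\sum_{x\in L}P_\beta(x)\,xx^T\;.
\end{equation}
If $L^*$ is the dual lattice and $L^\circ:=2\pi L^*$, Poisson summation gives (see Appendix \ref{a.1})
\begin{equation}\label{dual}
\Sigma_\beta(L)+\Sigma_{1/\beta}(L^\circ)=1\;.
\end{equation}
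Hence $0<\Sigma_\beta<1$, and we can define the {\it susceptibility}
\begin{equation}
\chi_\beta:=(1-\Sigma_\beta)^{-1}-1\;.
\end{equation}
Notice that $\Sigma_\beta\le\chi_\beta$, that $\Sigma_\beta\le1/2$ is equivalent to $\chi_\beta\le1$, and that $\chi_{1/\beta}(L^\circ)=\chi_\beta(L)^{-1}$.

The name comes from the following example. Consider charges $q\in\Z^n$ with energy $\frac12\langle q,Wq\rangle$, where $W$ is any positive-definite potential; this is the case $L=W^{1/2}\Z^n$. Two infinitesimal test charges placed in the gas interact through
$$
W-\beta W\,\E[qq^T]\,W=W^{1/2}(1+\chi_\beta)^{-1}W^{1/2}\;,
$$
so $1+\chi_\beta$ is the dielectric matrix.

Our main results are the next two theorems.

\begin{theorem}\label{t.1}
For every lattice, every $\beta>0$, every integer $K\ge1$ and every $s\ge4K^2$,
\begin{equation}\label{e.t1}
\chi_{s\beta}\le4\binom{2K}{K}^{-2}\Big(\frac{4K^2}{s}\Big)^{2K}\chi_\beta\;.
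\end{equation}
In particular, for $s\ge4$,
\begin{equation}\label{e.t1b}
\chi_{s\beta}\le\delta(s)\,\chi_\beta\;,\qquad
\delta(s):=\min\big\{16s^{-2},\;128\sqrt s\;4^{-\sqrt s}\big\}\;.
\end{equation}
\end{theorem}

\begin{theorem}\label{t.2}
If $\Sigma_\beta\le1/2$, then for every $s\ge400$
\begin{equation}\label{e.t2}
\chi_{s\beta}\le\frac s8\,e^{-s/400}\,\chi_\beta\;.
\end{equation}
\end{theorem}

Let $\lambda_1(\beta)\ge\dots\ge\lambda_n(\beta)$ be the eigenvalues of $\Sigma_\beta$. They are continuous, tend to $0$ as $\beta\to\infty$ and, by \eqref{dual}, tend to $1$ as $\beta\to0$. So each of them takes the value $1/2$.

\begin{corollary}\label{c.1}
Let $\beta_k$ be any solution of $\lambda_k(\beta_k)=1/2$. For $s\ge4$,
\begin{equation}
\lambda_k(s\beta_k)\le\delta(s)\;,\qquad 1-\lambda_k(\beta_k/s)\le\delta(s)\;.
\end{equation}
For $s\ge400$, both $\lambda_1(s\beta_1)$ and $1-\lambda_n(\beta_n/s)$ are at most $\frac s8e^{-s/400}$.
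\end{corollary}

\begin{corollary}\label{c.2}
Let $L$ be integral, i.e. $\langle x,y\rangle\in\Z$ for all $x,y\in L$. For $t\ge400$ and $u\in\R^n$,
\begin{equation}
\sum_{x\in L}\langle u,x\rangle^2e^{-\pi t|x|^2}\le\frac{e^{-t/400}}{16\pi}\,|u|^2\sum_{x\in L}e^{-\pi t|x|^2}\;.
\end{equation}
\end{corollary}

\begin{corollary}\label{c.3}
Suppose $\chi_{\beta_0}\le\kappa$. Let $K$ be the least positive integer with $\binom{2K}K\ge2\sqrt\kappa$, and set $\beta_*:=4K^2\beta_0$. For $\beta\ge400\beta_*$,
\begin{equation}
\chi_\beta\le\frac{\beta}{8\beta_*}\,e^{-\beta/(400\beta_*)}\;.
\end{equation}
\end{corollary}

Thus, if a family of integer charge gases has bounded dielectric matrix at one temperature, its susceptibility is exponentially small in $\beta$, uniformly in the family. Nothing is assumed on the underlying graphs or on the range of the potential.

The orders of decay above cannot be improved.

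\begin{proposition}\label{p.opt}\leavevmode
\begin{itemize}
\item[a)] For $L=\Z$, $\chi_{2\pi}=1$ and $\chi_{2\pi s}=e^{-(\pi+o(1))s}$ as $s\to\infty$.
\item[b)] For every large $s$ there are a lattice and a $\beta$ such that $\lambda_1(\beta)=1/2$ and $1-\lambda_1(\beta/s)\ge e^{-(2\pi+o(1))\sqrt s}$.
\item[c)] For all $\beta,\varepsilon>0$ there is a lattice whose sublattices all have covolume at least one, and such that $\lambda_1(\beta)\ge1-\varepsilon$.
\end{itemize}
\end{proposition}

\begin{remark}
In Theorem \ref{t.1} one cannot replace $\chi$ by $\Sigma$. If $L=\varepsilon\Z\oplus\varepsilon^{-1}\Z$ and $u=(1,1)/\sqrt2$, then $\Sigma_\beta[u]$ is close to $1/2$ throughout $\varepsilon^2\ll\beta\ll\varepsilon^{-2}$.
\end{remark}

\section{Strategy of the Proof}

We turn the estimate of $\chi_\beta$ into a problem of approximation: how close, near the origin, can a periodic function be to a linear one?

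Let $\cA$ be the set of entire functions $F$ on $\C^n$ that are real on $\R^n$, odd, and such that $F(z+x)=F(z)$ for all $x\in L$. Write the Taylor series as
$$
F(z)=\sum_{j\ \rm odd}\langle F_j,z^{\otimes j}\rangle\;,
$$
where $F_j\in(\R^n)^{\otimes j}$ is a symmetric tensor and the pairing is bilinear; in particular $F_1=\nabla F(0)$. With $|\cdot|$ the Euclidean norm of tensors, we measure the nonlinear part of $F$ on the scale $\tau>0$ by
\begin{equation}\label{defN}
\cN_\tau(F):=\sum_{j\ge3}j!\,\tau^{j-1}|F_j|^2\in[0,\infty]\;.
\end{equation}
Up to a factor $4$ in the temperature, $\chi_\beta[a]$ is the least value of $\cN_{1/\beta}$ among the functions with linear part $a$.

\begin{lemma}\label{l.low}
If $F\in\cA$ and $F_1=a$, then $\chi_\beta[a]\le\cN_{1/\beta}(F)$ for every $\beta>0$.
\end{lemma}

\begin{lemma}\label{l.up}
For every $\beta>0$ there is a linear map $a\mapsto F^a$ from $\R^n$ to $\cA$ such that $F^a_1=a$ and $\cN_{1/(4\beta)}(F^a)\le\chi_\beta[a]$.
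\end{lemma}

These are proved in Sec.~\ref{s.4}. The advantage of $\cA$ is that it is closed under two operations that can be used to cancel Taylor coefficients. The first is the dilation $F(z)\mapsto F(kz)$, with $k$ an integer.

\begin{lemma}\label{l.dil}
Let $F\in\cA$, $\tau>0$, let $K\ge1$ be an integer and $0<\rho\le K^{-2}$. There is $G\in\cA$ with $G_1=F_1$ and
\begin{equation}
\cN_{\rho\tau}(G)\le4\binom{2K}K^{-2}(K^2\rho)^{2K}\,\cN_\tau(F)\;.
\end{equation}
\end{lemma}

The second operation is to take an odd polynomial in several elements of $\cA$. It cancels about $1/\rho$ orders instead of $1/\sqrt\rho$, but it requires a good function for every direction.

\begin{lemma}\label{l.inv}
Let $a\mapsto F^a$ be a linear map from $\R^n$ to $\cA$ with $F_1^a=a$ and $\cN_\tau(F^a)\le|a|^2$ for all $a$. For every $a$ and every $0<\rho\le1/100$ there is $G\in\cA$ with $G_1=a$ and
\begin{equation}
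\cN_{\rho\tau}(G)\le\frac1{2\rho}\,e^{-1/(100\rho)}\,\cN_\tau(F^a)\;.
\end{equation}
\end{lemma}

The proofs are in Sec.~\ref{s.5} and Sec.~\ref{s.6}. We now deduce the two theorems. Set
$$
\tau=\frac1{4\beta}\;,\qquad\rho=\frac4s\;,\qquad\text{so that}\quad\rho\tau=\frac1{s\beta}\;,
$$
and take $F^a$ from Lemma \ref{l.up}.

If $s\ge4K^2$, apply Lemma \ref{l.dil} to $F^a$, and then Lemma \ref{l.low}, at inverse temperature $s\beta$, to the resulting $G$. This gives \eqref{e.t1}. The first bound in \eqref{e.t1b} is the case $K=1$. For the second take $K=\lfloor\sqrt s/2\rfloor$; since $\binom{2K}K\ge4^K/(2\sqrt K)$, the factor in \eqref{e.t1} is at most
$$
16K\cdot16^{-K}\le8\sqrt s\cdot16^{1-\sqrt s/2}=128\sqrt s\;4^{-\sqrt s}\;.
$$
This proves Theorem \ref{t.1}.

If $\Sigma_\beta\le1/2$, then $\cN_\tau(F^a)\le\chi_\beta[a]\le|a|^2$. For $s\ge400$ we can therefore use Lemma \ref{l.inv} in place of Lemma \ref{l.dil}, and we obtain \eqref{e.t2}. This proves Theorem \ref{t.2}. The corollaries and Proposition \ref{p.opt} are proved in Sec.~\ref{s.7}.

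\section{Gaussian Noise Modulo the Lattice}\label{s.4}

\subsection{Comparison of covariances}

Let $Z$ be a centered Gaussian vector in $\R^n$ with covariance $\tau$, and let $\gamma_\tau$ be its law. In the real space $L^2(\gamma_\tau)$, let $\Pi$ be the orthogonal projection on the $L$-periodic functions, i.e. the conditional expectation given $Z$ mod $L$. Set $\ell_u(z):=\langle u,z\rangle$, and define the symmetric matrix $M_\tau$ by
\begin{equation}\label{defM}
\tau M_\tau[u]:=\|\ell_u-\Pi\ell_u\|^2=\E\,\Var\big(\langle u,Z\rangle\,\big|\,Z\bmod L\big)\;.
\end{equation}
Equivalently,
\begin{equation}\label{gram}
(\Pi\ell_u,\ell_v)=(\Pi\ell_u,\Pi\ell_v)=\tau\langle u,(1-M_\tau)v\rangle\;.
\end{equation}
This is the estimation error in the mod-lattice channel of \cite{FTC}. In Statistical Mechanics, conditional laws of this kind are the models on the Nishimori line, see \cite{GS}.

\begin{lemma}\label{l.cmp}
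For every $\beta>0$,
\begin{equation}
M_{1/(4\beta)}\le\Sigma_\beta\le M_{1/\beta}\;.
\end{equation}
\end{lemma}

\begin{proof}
First let $\tau=1/\beta$. Given $Z\in L+y$, the law of $Z$ on $L+y$ is proportional to $e^{-\beta|z|^2/2}$. By \eqref{rs}, its covariance is at least $\Sigma_\beta/\beta$. Averaging over $y$ gives the second inequality.

For the first one let $\tau=1/(4\beta)$. Let $X$ have law $P_\beta$ and be independent of $Z$, and put
$$
A:=Z+X/2\;,\qquad B:=Z-X/2\;.
$$
Then
$$
\frac{|Z|^2}{2\tau}+\frac\beta2|X|^2=\beta\big(|A|^2+|B|^2\big)\;.
$$
Fix a fundamental cell $D$ of $L$. Since $A-B\in L$, we can write $A=Y+v$ and $B=Y+v'$, with $Y\in D$ and $v,v'\in L$. The map $(Z,X)\mapsto(Y,v,v')$ is a bijection from $\R^n\times L$ to $D\times L\times L$ that preserves the product of Lebesgue and counting measures. So the density of $(Y,v,v')$ is proportional to
$$
e^{-\beta|Y+v|^2}\,e^{-\beta|Y+v'|^2}\;,
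$$
and, given $Y$, the vectors $A$ and $B$ are independent and have the same law. As $Z=(A+B)/2$ and $X=A-B$,
$$
\Var(\langle u,Z\rangle\,|\,Y)=\frac12\Var(\langle u,A\rangle\,|\,Y)=\frac14\,\E[\langle u,X\rangle^2\,|\,Y]\;.
$$
Therefore $\E\Var(\langle u,Z\rangle\,|\,Y)=\tau\Sigma_\beta[u]$. Finally, $X$ is independent of $Z$, and $Y$ is a function of the pair $(Z\bmod L,\,X)$. Hence
$$
\tau M_\tau[u]=\E\Var\big(\langle u,Z\rangle\,\big|\,Z\bmod L,\,X\big)\le\E\Var(\langle u,Z\rangle\,|\,Y)=\tau\Sigma_\beta[u]\;.
$$
\end{proof}

The passage to the sum and difference of two copies is the classical duplication of variables, \cite{Gi}, \cite{RS1}. The factor $4$ is the same one that appears in the Bhattacharyya bound of coding theory.

\subsection{Proof of Lemmas \ref{l.low} and \ref{l.up}}

We use the Segal--Bargmann transform, $h\mapsto F(z)=\E\,h(z+Z)$. By Appendix \ref{a.2}, it is a linear bijection between the odd periodic $h\in L^2(\gamma_\tau)$ and the $F\in\cA$ with $\cN_\tau(F)<\infty$, and
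\begin{equation}\label{sb}
(h,\ell_v)=\tau\langle F_1,v\rangle\;,\qquad\|h\|^2=\tau\big(|F_1|^2+\cN_\tau(F)\big)\;.
\end{equation}

Consider Lemma \ref{l.low}, and set $\tau=1/\beta$. We may assume $\cN_\tau(F)<\infty$ and $a\ne0$. Let $h$ correspond to $F$, and let $u:=(1-\Sigma_\beta)^{-1}a$. By \eqref{gram} and Lemma \ref{l.cmp},
$$
\|\Pi\ell_u\|^2\le\tau(1-\Sigma_\beta)[u]=\tau\langle a,u\rangle\;.
$$
Since $h$ is periodic,
$$
\tau\langle a,u\rangle=(h,\ell_u)=(h,\Pi\ell_u)\le\|h\|\big(\tau\langle a,u\rangle\big)^{1/2}\;.
$$
Thus $\|h\|^2\ge\tau\langle a,u\rangle=\tau(|a|^2+\chi_\beta[a])$, and the lemma follows from \eqref{sb}.

Consider Lemma \ref{l.up}, and set $\tau=1/(4\beta)$. By Lemma \ref{l.cmp}, $1-M_\tau\ge1-\Sigma_\beta>0$. Define
$$
h^a:=\Pi\ell_u\;,\qquad u:=(1-M_\tau)^{-1}a\;.
$$
This function is periodic and depends linearly on $a$. It is odd, because $\Pi$ commutes with $z\mapsto-z$. Let $F^a$ be its transform. By \eqref{gram} and \eqref{sb}, $F^a_1=a$ and
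$$
|a|^2+\cN_\tau(F^a)=(1-M_\tau)^{-1}[a]\le(1-\Sigma_\beta)^{-1}[a]=|a|^2+\chi_\beta[a]\;.
$$
This proves the lemma. \qed

\section{Integer Dilations}\label{s.5}

We prove Lemma \ref{l.dil}. The construction is Richardson's extrapolation, \cite{Ri}; its weights are those of the central difference formula for a first derivative.

Define real numbers $b_1,\dots,b_K$ by the partial fraction decomposition
\begin{equation}\label{pf}
1-\prod_{l=1}^K\frac{-l^2y}{1-l^2y}=\sum_{k=1}^K\frac{b_k}{1-k^2y}\;,
\end{equation}
which exists because the left side has simple poles and vanishes at infinity. Set
$$
G(z):=\sum_{k=1}^K\frac{b_k}k\,F(kz)\;,\qquad\mu_m:=\sum_{k=1}^Kb_kk^{2m}\;.
$$
Since $kL\subset L$, the function $G$ is in $\cA$; and $G_{2m+1}=\mu_mF_{2m+1}$.

The number $\mu_m$ is the coefficient of $y^m$ in \eqref{pf}. Hence $\mu_0=1$, and $\mu_m=0$ for $1\le m<K$. For $m\ge K$, writing $[y^r]$ for the coefficient of $y^r$,
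$$
|\mu_m|=(K!)^2\,[y^{m-K}]\;\frac{g(y)}{1-K^2y}\;,\qquad g(y):=\prod_{l<K}\frac1{1-l^2y}\;.
$$
The Taylor coefficients of $g$ are nonnegative, so the last coefficient is at most $K^{2(m-K)}g(K^{-2})$. Besides,
$$
g(K^{-2})=\frac{K^{2K-2}}{\prod_{l<K}(K-l)(K+l)}=\frac{K^{2K-1}}{(2K-1)!}\;.
$$
Therefore
\begin{equation}
|\mu_m|\le\frac{(K!)^2}{K\,(2K-1)!}\,K^{2m}=2\binom{2K}K^{-1}K^{2m}\;.
\end{equation}
Since $K^2\rho\le1$, we conclude that
\begin{align*}
\cN_{\rho\tau}(G)&=\sum_{m\ge K}\mu_m^2\rho^{2m}\,(2m+1)!\,\tau^{2m}|F_{2m+1}|^2\\
&\le4\binom{2K}K^{-2}(K^2\rho)^{2K}\,\cN_\tau(F)\;.
\end{align*}
Lemma \ref{l.dil} is proved. \qed

\section{Inversion of a Periodic Map}\label{s.6}

We prove Lemma \ref{l.inv}. Replacing $L$ by $\tau^{-1/2}L$ and each $F(z)$ by $\tau^{-1/2}F(\tau^{1/2}z)$, we may assume $\tau=1$.

The functions $F^a$ are the components of an odd, periodic, entire map $H:\C^n\to\C^n$ that is tangent to the identity:
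$$
\langle a,H(z)\rangle=F^a(z)=\sum_{j\ \rm odd}\langle H_ja,z^{\otimes j}\rangle\;.
$$
Here $H_j:\R^n\to(\R^n)^{\otimes j}$ is the linear map $a\mapsto F^a_j$, and $H_1=1$. Fix $a$ and put $\nu:=\cN_1(F^a)^{1/2}$. By hypothesis, with $\|\cdot\|$ the operator norm,
\begin{equation}\label{Hj}
\|H_j\|\le\frac1{\sqrt{j!}}\quad(j\ge1)\;,\qquad|H_ja|\le\frac\nu{\sqrt{j!}}\quad(j\ge3)\;.
\end{equation}
We shall compose $H$ with a truncation of its inverse, and estimate the result by Cauchy's method of majorants. The dimension does not enter, because the operator norm of a tensor product is the product of the operator norms.

\subsection{The formal inverse}

Define linear maps $Q_N:\R^n\to(\R^n)^{\otimes N}$ by $Q_1:=1$ and, for $N\ge2$,
\begin{equation}\label{Qrec}
Q_N:=-\sum_{\substack{j\ge3\\ j\ \rm odd}}\ \sum_{\substack{N_1+\dots+N_j=N\\ N_i\ge1}}(Q_{N_1}\otimes\dots\otimes Q_{N_j})\,H_j\;.
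\end{equation}
By induction, $Q_N=0$ for even $N$. Let $Q$ be the formal power series map given by $\langle v,Q(w)\rangle=\sum_N\langle Q_Nv,w^{\otimes N}\rangle$. Then \eqref{Qrec} says that $H\circ Q$ is the identity. Formal maps tangent to the identity form a group under composition, so $Q\circ H$ is the identity as well.

Let $q_1:=1$ and, for $N\ge2$,
$$
q_N:=\sum_{\substack{j\ge3\\ j\ \rm odd}}\frac1{\sqrt{j!}}\sum_{\substack{N_1+\dots+N_j=N\\N_i\ge1}}q_{N_1}\cdots q_{N_j}\;.
$$
By \eqref{Hj} and induction, $\|Q_N\|\le q_N$. In \eqref{Qrec} the first map applied is some $H_j$ with $j\ge3$; hence we also have
\begin{equation}\label{Qa}
|Q_Na|\le\nu\,q_N\qquad(N\ge2)\;.
\end{equation}
Let $S_J:=\sum_{N\le J}q_N(2/5)^N$. We claim that
\begin{equation}\label{SJ}
S_J\le\frac12\qquad\text{for all }J\;.
\end{equation}
This holds for $J=1$; and if it holds for $J$, the recursion gives
$$
S_{J+1}\le\frac25+\sum_{\substack{j\ge3\\ j\ \rm odd}}\frac{S_J^{\,j}}{\sqrt{j!}}\le\frac25+\frac1{6\sqrt6}<\frac12\;.
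$$

\subsection{Truncation}

Let $J:=\lfloor1/(100\rho)\rfloor\ge1$, and define
\begin{equation}
G(z):=\sum_{N\le J}\big\langle Q_Na,\,H(z)^{\otimes N}\big\rangle\;.
\end{equation}
This is an odd real polynomial in the components of $H$, so $G\in\cA$. The terms of $\langle a,Q(H(z))\rangle$ that we have omitted are of order larger than $J$. Hence $G_1=a$, and $G_m=0$ for $2\le m\le J$.

For $m>J$, the tensor $G_m$ is the symmetrization of
$$
\sum_{N\le J}\ \sum_{j_1+\dots+j_N=m}(H_{j_1}\otimes\dots\otimes H_{j_N})\,Q_Na\;,
$$
where the $j_i$ are odd. Symmetrization does not increase the norm. We use the second bound of \eqref{Hj} for $N=1$, and the first one together with \eqref{Qa} for $N\ge2$. This gives
\begin{equation}\label{Gm}
|G_m|\le\nu\;[x^m]\sum_{N\le J}q_N\,\eta(x)^N\;,\qquad\eta(x):=\sum_{j\ \rm odd}\frac{x^j}{\sqrt{j!}}\;.
\end{equation}
For $x>0$, by the Cauchy--Schwarz inequality,
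$$
\eta(x)^2\le\sum_{j\ge1}2^{-j}\;\sum_{j\ge1}\frac{(2x^2)^j}{j!}\le e^{2x^2}\;.
$$
The series in \eqref{Gm} has nonnegative coefficients. Therefore, by \eqref{SJ}, for every $x>0$,
$$
|G_m|\le\nu\,x^{-m}\sum_{N\le J}q_Ne^{Nx^2}\le\frac\nu2\,x^{-m}\Big(\frac52\Big)^Je^{Jx^2}\;.
$$
Choose $x^2=m/(2J)$. Using $m!\le m^m$, $J<m$ and $25e/2<34$, we find
\begin{equation}
m!\,|G_m|^2\le\frac{\nu^2}4\Big(\frac{25}4\Big)^J(2eJ)^m\le\frac{\nu^2}4\,(34J)^m\;.
\end{equation}
Finally, $34J\rho\le0.34<1/e$ and $J+1>1/(100\rho)$, so that
$$
\cN_\rho(G)\le\frac{\nu^2}{4\rho}\sum_{m>J}e^{-m}\le\frac{\nu^2}{2\rho}\,e^{-1/(100\rho)}\;.
$$
Lemma \ref{l.inv} is proved. \qed

\section{Consequences and Examples}\label{s.7}

\subsection{Proof of the corollaries}

The $k$-th eigenvalue of $\chi_\beta$ is $\omega_k(\beta):=\lambda_k(\beta)/(1-\lambda_k(\beta))$. By \eqref{e.t1b} and the min-max principle, $\omega_k(s\beta)\le\delta(s)\,\omega_k(\beta)$. Take $\beta=\beta_k$ and $\beta=\beta_k/s$, and use
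$$
\omega_k(\beta_k)=1\;,\qquad\lambda_k\le\omega_k\;,\qquad1-\lambda_k\le1/\omega_k\;.
$$
This gives the first part of Corollary \ref{c.1}. For the second part, note that $\Sigma_{\beta_1}(L)\le1/2$ and, by \eqref{dual}, $\Sigma_{1/\beta_n}(L^\circ)\le1/2$; then apply Theorem \ref{t.2} to $L$ and to $L^\circ$.

If $L$ is integral, then $L\subset L^*$. By \eqref{sub} and \eqref{dual},
$$
\Sigma_{2\pi}(L)\le\Sigma_{2\pi}(L^*)=\Sigma_{1/(2\pi)}(L^\circ)=1-\Sigma_{2\pi}(L)\;.
$$
So $\Sigma_{2\pi}\le1/2$, and Theorem \ref{t.2} gives $\Sigma_{2\pi t}\le\frac t8e^{-t/400}$. Dividing by $2\pi t$ we obtain Corollary \ref{c.2}.

In the setting of Corollary \ref{c.3}, inequality \eqref{e.t1} with $s=4K^2$ gives $\chi_{\beta_*}\le1$. The claim is then Theorem \ref{t.2} at $\beta_*$. \qed

\subsection{Proof of Proposition \ref{p.opt}}

Write $\sigma_\beta:=\Sigma_\beta(\Z)$ and $\xi_\beta:=\chi_\beta(\Z)$. By \eqref{dual}, $\xi_{2\pi/t}=1/\xi_{2\pi t}$, and in particular $\xi_{2\pi}=1$. As $t\to\infty$ the points $\pm1$ dominate, and $\xi_{2\pi t}\sim4\pi te^{-\pi t}$. This proves a).

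For b) and c) we stretch $\Z^n$ along the diagonal. Let $u:=n^{-1/2}(1,\dots,1)$ and, for $\alpha>0$,
$$
L_{n,\alpha}:=(1+\alpha uu^T)^{1/2}\,\Z^n\;.
$$
Let $x_1,\dots,x_n$ be independent, each with the law $P_\beta$ of $\Z$, and put $S:=\langle u,x\rangle$ and $w:=e^{-\alpha\beta S^2/2}$. The matrix $\Sigma_\beta(L_{n,\alpha})$ commutes with the permutations of the coordinates. Therefore it acts on $\R u$ and on $u^\perp$ as multiplication by
$$
\beta(1+\alpha)\frac{\E[S^2w]}{\E[w]}\qquad\text{and}\qquad\frac\beta2\,\frac{\E[(x_1-x_2)^2w]}{\E[w]}\;,
$$
respectively. As $n\to\infty$, $S$ converges in law to a Gaussian variable of variance $\sigma_\beta/\beta$, independent of $x_1,x_2$. Hence the two numbers converge to
$$
\frac{(1+\alpha)\sigma_\beta}{1+\alpha\sigma_\beta}\qquad\text{and}\qquad\sigma_\beta\;,
$$
uniformly for $\alpha$ in compact subsets of $(0,\infty)$. In terms of the susceptibility,
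\begin{equation}\label{lim}
\lim_{n\to\infty}\|\chi_\beta(L_{n,\alpha})\|=(1+\alpha)\,\xi_\beta\;.
\end{equation}

The stretching does not decrease any Gram determinant, so all sublattices of $L_{n,\alpha}$ have covolume at least one. Taking $\alpha$, and then $n$, large in \eqref{lim} proves c).

For b), take $\beta=2\pi\sqrt s$ with $s$ so large that $\xi_\beta<1$, and let $1+\alpha=1/\xi_\beta$. The limit \eqref{lim} is strictly increasing in $\alpha$. So, by the intermediate value theorem, there are $\alpha_n\to\alpha$ such that $\|\chi_\beta(L_{n,\alpha_n})\|=1$, i.e. $\lambda_1(\beta)=1/2$, for all large $n$. At $\beta/s=2\pi/\sqrt s$ we have
$$
\lim_{n\to\infty}\|\chi_{\beta/s}(L_{n,\alpha_n})\|=(1+\alpha)\,\xi_{\beta/s}=\xi_\beta^{-2}\;.
$$
Hence, for large $n$, $1-\lambda_1(\beta/s)\ge\xi_\beta^2/3=e^{-(2\pi+o(1))\sqrt s}$. \qed

\appendix

\section{Duality and Correlation Inequality}\label{a.1}

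The facts in this appendix are known; we recall the short proofs. Let
$$
\vartheta(y):=\sum_{x\in L}e^{-\beta|x+y|^2/2}\;,
$$
and let $\Cov_y$ be the covariance matrix of the probability on $L+y$ proportional to $e^{-\beta|z|^2/2}$. Then $\nabla^2\log\vartheta(y)=\beta^2\Cov_y-\beta$, and $\Cov_0=\Sigma_\beta/\beta$.

By Poisson summation, $\vartheta(y)$ is a constant multiple of $\sum_{w\in L^\circ}e^{-|w|^2/(2\beta)}e^{i\langle w,y\rangle}$. Hence $\nabla^2\log\vartheta(0)=-\beta\,\Sigma_{1/\beta}(L^\circ)$, which is \eqref{dual}.

The next inequality and its proof are due to Regev and Stephens-Davidowitz, \cite{RS1}:
\begin{equation}\label{rs}
\Cov_y\ge\Cov_0\qquad\text{for all }y\in\R^n\;.
\end{equation}
For a coset $c$ of $L$ in $\frac12L$, put $\Theta_c(p):=\sum_{v\in c}e^{-\beta|v+p|^2}$. The map $(x,x')\mapsto\big(\frac{x+x'}2,\frac{x-x'}2\big)$ is a bijection from $L\times L$ to the union of the sets $c\times c$. Therefore
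$$
\vartheta(p+p')\,\vartheta(p-p')=\sum_c\Theta_c(p)\,\Theta_c(p')\;.
$$
Taking $p=(y+v)/2$ and $p'=(y-v)/2$, the Cauchy--Schwarz inequality gives
$$
\vartheta(y)^2\vartheta(v)^2\le\vartheta(y+v)\,\vartheta(y-v)\,\vartheta(0)^2\;.
$$
To second order in $v$ this is $\nabla^2\log\vartheta(0)\le\nabla^2\log\vartheta(y)$, i.e. \eqref{rs}.

Finally, let $L\subset L'$ be two lattices of rank $n$. Conditioning the Gaussian measure of $L'$ on the coset modulo $L$ and using \eqref{rs}, we obtain
\begin{equation}\label{sub}
\Sigma_\beta(L)\le\Sigma_\beta(L')\;.
\end{equation}

\section{Segal--Bargmann Transform}\label{a.2}

For $h\in L^2(\gamma_\tau)$ and $z\in\R^n$ set
$$
F(z):=\E\,h(z+Z)=\E\Big[h(Z)\,e^{\langle z,Z\rangle/\tau-|z|^2/(2\tau)}\Big]\;.
$$
By the Cauchy--Schwarz inequality, the expectation converges absolutely. We use the following classical fact, \cite{Bar}, \cite{Ja}, which is the Hermite expansion of $h$. The map $h\mapsto F$ is a bijection from $L^2(\gamma_\tau)$ to the space of power series $\sum_{j\ge0}\langle F_j,z^{\otimes j}\rangle$ with real symmetric coefficients and $\sum_jj!\,\tau^j|F_j|^2<\infty$. These series are entire, and
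$$
\|h\|^2=\sum_{j\ge0}j!\,\tau^j|F_j|^2\;.
$$
Differentiation at $z=0$ gives $F_1=\tau^{-1}\E[h(Z)Z]$. The map commutes with $z\mapsto-z$, so $h$ is odd if and only if $F$ is odd. This gives \eqref{sb}.

It remains to check that periodicity is preserved in both directions. If $h$ is periodic, then $F$ is periodic on $\R^n$, and hence on $\C^n$. Conversely, suppose that $F$ is periodic. For $x\in L$ put $f:=h(\cdot+x)-h$. Then, for every $z\in\R^n$,
$$
\E\,f(z+Z)=F(z+x)-F(z)=0\;,
$$
with absolute convergence. Thus the signed measure $f\,d\gamma_\tau$ has a Laplace transform that converges everywhere and vanishes identically. It follows that $f=0$ almost everywhere, so $h$ is periodic.

\end{document}
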